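\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\Bt}{\widetilde{\mathcal{B}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
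\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\qexp}{\operatorname{qexp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coev}{\operatorname{coev}}

\begin{document}

\title{Cauchy's theorem and cyclotomicity for finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We first prove Cauchy's theorem for all finite tensor categories over $\CC$,
semisimple or not: the Frobenius--Perron dimension and the quasi-exponent have
the same prime divisors. We also show that all Frobenius--Perron dimensions in
such a category are cyclotomic integers. As a consequence of the method, every
finite tensor category of prime dimension is semisimple and pointed, hence
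group-theoretical. Finally, we deduce that the Hilbert series of a finite
dimensional Nichols algebra over a finite group $G$ is a product of cyclotomic
polynomials, and that every prime dividing its dimension divides $|G|$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A group-theoretical category is built from a finite group, and Gelaki and Naidu
\cite{GN} showed how to read several of its invariants from that group. Behind
their work lies a wider question: how far are Hopf algebras and tensor
categories governed by the laws of finite group theory when no group is given?
Three basic answers are known for semisimple categories. Cauchy's theorem holds,
dimensions are cyclotomic integers, and a category of prime dimension comes from
a cyclic group. The known proofs rest on the class equation or on the Verlinde
formula, and both need semisimplicity. In this paper we prove all three
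statements for arbitrary finite tensor categories over $\CC$.

Etingof and Gelaki \cite{EG1} asked whether every prime dividing the dimension
of a semisimple Hopf algebra divides its exponent. This was proved by Kashina,
Sommerh\"auser and Zhu \cite{KSZ}. It was extended to semisimple quasi-Hopf
algebras by Ng and Schauenburg \cite{NS}, and to spherical fusion categories by
Bruillard, Ng, Rowell and Wang \cite{BNRW}. Without semisimplicity the exponent
is usually infinite, and its place is taken by the quasi-exponent
\cite{EG2, E1}. Our main result is that the Frobenius--Perron dimension and the
quasi-exponent of any finite tensor category have the same prime divisors (see
Theorem \ref{cauchy} and Corollary \ref{main corollary}). We assume neither a
pivotal structure nor integrality. As far as we know, the result is new even for
finite dimensional Hopf algebras.

Frobenius--Perron dimensions in a fusion category are cyclotomic integers
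\cite{ENO}. We extend this to all finite tensor categories (see Corollary
\ref{cyclotomic}). A Hopf algebra of prime dimension is a group algebra
\cite{Z}, and a fusion category of prime dimension is pointed \cite{ENO}. The
quasi-Hopf case was taken up by Etingof \cite{E2}, who found restrictions on a
possible non-semisimple example. We show that there is none: every finite tensor
category of prime dimension $p$ is equivalent to some $\Vect_{\ZZ/p\ZZ}^\omega$
(see Theorem \ref{prime}). For recent progress on Hopf algebras of dimension $pq$
and on quasitriangular Hopf algebras of square-free dimension see
\cite{ZLY, BYZ}.

Our results also apply to finite dimensional Nichols algebras over a finite group
$G$, which are Hopf algebras in the group-theoretical category $\Z(\Vect_G)$. In
the known examples the Hilbert series is a product of cyclotomic polynomials. For
diagonal type this follows from the PBW theorem. Lentner and Lochmann \cite{LL}
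proved such a factorization of graded characters for a further family, and
checked it by computer in other examples. We prove that it always holds, and that
the primes dividing the dimension divide $|G|$ (see Corollary \ref{nichols}).

The proofs study the braided rotation of a tensor power $V^{\ot m}$. The idea of
reducing its trace modulo a prime is taken from \cite{KSZ, NS}. For
non-semisimple Hopf algebras, related traces were introduced by Kashina,
Montgomery and Ng \cite{KMN}, and Shimizu \cite{S1} studied them as linearly
recursive sequences in $m$. We prove a categorical form of this recursion, which
shows that the trace is a polynomial in $m$ on each residue class. We then
compare two ways of reaching the constant term of this polynomial: $m$ a large
prime, and $m$ a large power of a fixed prime. This comparison replaces the
Galois symmetry of the $S$-matrix. The other half of Cauchy's theorem comes from
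counting Galois conjugates of the eigenvalues of the rotation.

The paper is arranged as follows. Section 2 collects what we need about finite
tensor categories, twists and algebraic numbers.

In Section 3 we show that a prime which does not divide the dimension of a
braided finite tensor category does not divide the order of its monodromy.

In Section 4 we prove that traces of rotations are polynomial on residue classes,
and derive congruences for tensor powers of projective objects.

In Section 5 we prove Cauchy's theorem and the cyclotomicity of dimensions.

In Section 6 we classify finite tensor categories of prime dimension.

In Section 7 we give the applications to Hopf algebras and Nichols algebras.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Finite tensor categories}\hfill
\label{ftc}

We work over $\CC$, follow the terminology of \cite{EGNO}, and suppress
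associativity constraints. The left dual $X^*$ comes with
$\ev_X:X^*\ot X\to\one$ and $\coev_X:\one\to X\ot X^*$. The eigenvalues of an
endomorphism of an object are the roots of its minimal polynomial.

Let $\C$ be a finite tensor category, $\Irr(\C)$ its set of simple objects up to
isomorphism, and $P_Y$ the projective cover of $Y\in\Irr(\C)$. The
\emph{dimension} of $\C$ is the algebraic integer
$$\FP(\C)=\sum_{Y\in\Irr(\C)}\FP(Y)\FP(P_Y).$$
Projective objects form a tensor ideal and are injective, and $\C$ is semisimple
if and only if $\one$ is projective. Let $\Gr(\C)$ be the Grothendieck ring, and
let $K(\C)$ be the free abelian group on the $P_Y$. The coordinates in $K(\C)$ of
a projective object $V$ are, up to a permutation, the numbers $\dim\Hom(W,V)$,
$W\in\Irr(\C)$, because these are the multiplicities of the injective hulls.

Let $\B$ be a braided finite tensor category. Then $\Gr(\B)$ is commutative and
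$X^{**}\cong X$ for all $X$. The group $K(\B)$ is a $\Gr(\B)$-module and a
commutative ring, possibly without unit, and the natural map $K(\B)\to\Gr(\B)$ is
multiplicative. A \emph{character} of $\B$ is a unital ring homomorphism
$\chi:\Gr(\B)\to\CC$. Its values are algebraic integers, and
$|\chi(X)|\le\FP(X)$ for every object $X$. Put
$$R_\chi:=\sum_{Y\in\Irr(\B)}\chi(Y^*)\,[P_Y]\in K(\B)\ot\CC,\qquad
f_\chi:=\sum_{Y\in\Irr(\B)}\chi(Y^*)\chi(P_Y).$$
Following \cite{O}, we call $f_\chi$ the \emph{formal codegree} of $\chi$. It may
be zero if $\B$ is not semisimple. For $\chi=\FP$ it equals $\FP(\B)$. The
multiplicity of $P_Z$ in $X\ot P_Y$ is $[X^*\ot Z:Y]$. Hence
\begin{equation}\label{regular}
[X]\,R_\chi=\chi(X)R_\chi,\qquad R_\chi^2=f_\chi R_\chi .
\end{equation}

\subsection{The quasi-exponent and non-degeneracy}\hfill
\label{quasi}

Let $c$ be the braiding of $\B$, and let $\mu_{X,Y}:=c_{Y,X}\circ c_{X,Y}$ be the
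\emph{monodromy}. By \cite{E1} there is a positive integer $N$ such that
$\mu_{X,Y}^N$ is unipotent for all $X,Y$. We denote the least one by $N(\B)$. It
is the least common multiple of the orders of the eigenvalues of $\mu_{X,Y}$ for
simple $X,Y$. Put
$$M(\B):=\begin{cases}N(\B)&\text{if $N(\B)$ is odd,}\\
2N(\B)&\text{if $N(\B)$ is even.}\end{cases}$$
Thus $M(\B)$ and $N(\B)$ have the same prime divisors.

\begin{definition}[\cite{E1}]
The \emph{quasi-exponent} of a finite tensor category $\C$ is
$\qexp(\C):=N(\Z(\C))$, where $\Z(\C)$ is the Drinfeld center.
\end{definition}

Let $\Lc=\int^{X}X^*\ot X$ be the coend of $\B$, with structure maps
$i_X:X^*\ot X\to\Lc$. The same object is obtained if $X$ runs over any finite set
of objects containing a projective generator \cite[Section 5.1]{KL}. In
particular $\Lc$ is the cokernel of a map between finite direct sums. The
category $\B$ is \emph{non-degenerate} if the pairing $\omega:\Lc\ot\Lc\to\one$
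defined by
$$\omega\circ(i_X\ot i_Y)=(\ev_X\ot\ev_Y)\circ(\id_{X^*}\ot\mu_{X,Y^*}\ot\id_Y)$$
is non-degenerate. By \cite{S2} this is equivalent to factorizability.

We use the following facts from \cite[Sections 6.1, 6.2, 7.16 and 8.6]{EGNO}. The
center $\Z(\C)$ is a non-degenerate braided finite tensor category of dimension
$\FP(\C)^2$. The forgetful functor $\Z(\C)\to\C$ takes projective objects to
projective objects, and its right adjoint $I$ satisfies
$\FP(I(X))=\FP(\C)\FP(X)$.

\subsection{Twists and rotations}\hfill
\label{twists}

We do not assume that $\B$ has a ribbon structure, so we recall how to adjoin
one. For Hopf algebras the construction is in \cite{RT}.

Let $N=N(\B)$. The \emph{Casimir} is the natural automorphism $\nu$ of the
identity functor defined by
\begin{equation}\label{casimir}
\mu_{X,X^*}\circ\coev_X=(\nu_X^{-1}\ot\id_{X^*})\circ\coev_X .
\end{equation}
A polynomial that annihilates $\mu_{X,X^*}$ also annihilates $\nu_X^{-1}$, so
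$\nu^N$ is unipotent. We have the standard identities
$$\nu_{X\ot Y}=\mu_{X,Y}^2\circ(\nu_X\ot\nu_Y),\qquad \nu_{X^*}=(\nu_X)^*.$$
The first is obtained by applying the full twist on four strands to
$\coev_{X\ot Y}$ in two ways. The second follows from the first, applied to
$\coev_X$.

Let $\Bt$ be the category of pairs $(X,t_X)$, where $X\in\B$ and $t_X\in\End(X)$
satisfies $t_X^2=\nu_X$. Morphisms are the morphisms of $\B$ that commute with
the maps $t$. Put
$$t_{X\ot Y}:=\mu_{X,Y}\circ(t_X\ot t_Y),\qquad t_{X^*}:=(t_X)^*.$$
Then $\Bt$ is an abelian ribbon category with twist $t$, and the forgetful
functor $\Bt\to\B$ is exact and braided. Every object of $\B$ lifts to $\Bt$,
since an invertible element of a finite dimensional algebra has a square root.
The simple objects of $\Bt$ are the pairs $(Y,\lambda)$ with $Y\in\Irr(\B)$ and
$\lambda^2=\nu_Y$. All eigenvalues of $t$ are $2N$-th roots of unity.

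\begin{lemma}\label{odd ribbon}
If $N$ is odd, then $\B$ has a ribbon structure $\theta$ such that
$\theta^2=\nu$ and $\theta^N$ is unipotent.
\end{lemma}
\begin{proof}
Let $\theta$ be the square root of $\nu$ which is a polynomial in $\nu$ and whose
eigenvalues are $N$-th roots of unity. It is natural and commutes with duality.
The maps $\theta_{X\ot Y}$ and $\mu_{X,Y}\circ(\theta_X\ot\theta_Y)$ are
commuting square roots of $\nu_{X\ot Y}$. Their quotient is an involution whose
eigenvalues have odd order, so it is the identity.
\end{proof}

For $X\in\Bt$ put
$\coev'_X:=c_{X,X^*}\circ(t_X\ot\id)\circ\coev_X:\one\to X^*\ot X$. For any
morphism $F:X\ot A\to X\ot A'$ of $\B$ define the partial trace
$$\ptr_X(F):=(\ev_X\ot\id_{A'})\circ(\id_{X^*}\ot F)\circ(\coev'_X\ot\id_A)
:A\to A'.$$
On morphisms of $\Bt$ it obeys the usual rules of a ribbon category. In
particular $\ptr_{X\ot X'}=\ptr_{X'}\circ\ptr_X$ and $\ptr_X(c_{X,X})=t_X$.

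For $V\in\Bt$ and $m\ge1$, the \emph{rotation} of $X=V^{\ot m}$ is
$$\rho_m:=c_{V,V^{\ot(m-1)}}\circ(t_V\ot\id)\in\End(X).$$
We always identify $X\ot V$ with $V\ot X$, both being $V^{\ot(m+1)}$. Then
\begin{equation}\label{rotation}
\rho_m^m=t_X,\qquad \ptr_V(c_{V,X})=\rho_m .
\end{equation}
The first identity holds because $(\sigma_{m-1}\cdots\sigma_1)^m$ is the full
twist in the braid group. The second follows from $\ptr_V(c_{V,V})=t_V$.

\subsection{Some facts from number theory}\hfill
\label{numbers}

The letters $p,q,r$ denote rational primes. A \emph{prime $\fq$ above $q$} is a
maximal ideal containing $q$ in the ring of all algebraic integers. For
$x,y\in\Qb$ we write $x\equiv y\pmod\fq$ if $x-y$ lies in the maximal ideal of
the localization at $\fq$. Congruences in a free abelian group tensored with
$\Qb$ are taken coordinatewise. An algebraic integer \emph{has $q$ as a prime
divisor} if it lies in some prime above $q$, that is, if $q$ divides its norm.

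A root of unity of $q$-power order is congruent to $1$ modulo $\fq$. Every
$\fq$-unit is congruent to a root of unity of order prime to $q$. Two algebraic
numbers that are congruent modulo primes above infinitely many $r$ are equal.

We use Chebotarev's theorem in the following form. Let $L$ be a finite Galois
extension of $\QQ$ containing a primitive $M$-th root of unity $\zeta_M$, and let
$\sigma\in\Gal(L/\QQ(\zeta_M))$. Then for infinitely many primes
$r\equiv1\pmod M$ there is a prime $\fr$ above $r$ such that
$x^r\equiv\sigma(x)\pmod\fr$ for all algebraic integers $x\in L$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The primes dividing the order of the monodromy}

In this section we prove one half of Cauchy's theorem. Here $\B$ is any braided
finite tensor category, $N=N(\B)$, and $q$ is a prime. Call a simple object
$(Y,\lambda)$ of $\Bt$ \emph{$q$-singular} if $q$ divides the order of $\lambda$,
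and \emph{$q$-regular} otherwise.

\begin{lemma}\label{singular}
There is an integer $s\ge0$ with the following property. For every $X\in\Bt$,
every $q$-singular simple object $(Y,\lambda)$ and every $k\ge s$, the
multiplicity of $(Y,\lambda)$ in $X^{\ot q^k}$ is divisible by $q^{k-s}$.
\end{lemma}
\begin{proof}
A braided finite tensor category is specified by a finite dimensional algebra,
finitely many finite dimensional bimodules, and finitely many linear maps. So
$\B$ is obtained by extension of scalars from a finitely generated subfield
$F\subset\CC$. We enlarge $F$ so that it contains the $2N$-th roots of unity and
so that all simple objects and their projective covers are defined over $F$. Then
$F_0:=F\cap\Qb$ is a number field. Let $q^s$ be the largest power of $q$ dividing
$[F_0:\QQ]$.

The multiplicity depends only on the class of $X$ in $\Gr(\Bt)$. So we may assume
that $X$ is a direct sum of simple objects, and then $(X,t_X)$ is defined over
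$F$. Let $m=q^k$. The rotation $\rho_m$ acts on $\Hom_\B(P_Y,X^{\ot m})$. Its
characteristic polynomial has coefficients in $F$ and, by \eqref{rotation}, its
roots are roots of unity. Hence the coefficients lie in $F_0$.

Apply the exact functor $\Hom_\B(P_Y,-)$ to a composition series of $X^{\ot m}$
in $\Bt$. Since $\rho_m^m$ is the twist, the multiplicity of $(Y,\lambda)$ is the
number of eigenvalues $\xi$ of $\rho_m$ on this space with $\xi^m=\lambda$,
counted with multiplicity. These eigenvalues form a union of orbits of
$\Gal(\Qb/F_0)$. The order of each $\xi$ is divisible by $q^{k+1}$, so $q^k$
divides $[F_0(\xi):\QQ]$. Therefore the length $[F_0(\xi):F_0]$ of its orbit is
divisible by $q^{k-s}$.
\end{proof}

The next statement resembles Osima's theorem that the block idempotents of a
finite group are supported on $q$-regular elements.

\begin{lemma}\label{idempotent}
Let $O$ be the ring of integers of a finite extension of $\QQ_q$. Every
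idempotent of $A:=\Gr(\Bt)\ot O$ is a linear combination of $q$-regular simple
objects.
\end{lemma}
\begin{proof}
The commutative ring $A$ is a finite product of complete local rings. Let $J$ be
its radical, and choose a power $Q$ of $q$ such that $x^Q=x$ for all $x\in A/J$.
For $x\in A$ the limit $\tau(x):=\lim_k x^{Q^k}$ exists. It is multiplicative in
$x$ and congruent to $x$ modulo $J$.

Let $A_0$ be the $O$-span of the elements $\tau([X])$, $X\in\Bt$. It is a
subalgebra of $A$ which maps onto $A/J$. By Lemma \ref{singular}, its elements
have coefficient zero at every $q$-singular object. Every idempotent of $A/J$
lifts to $A_0$, and its lift to $A$ is unique because $A$ is commutative. So
$A_0$ contains all idempotents of $A$.
\end{proof}

\begin{theorem}\label{first half}
Suppose that $\FP(\B)\not\equiv0\pmod\fq$ for some prime $\fq$ above $q$. Then
$q$ does not divide $N(\B)$.
\end{theorem}
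\begin{proof}
Let $L\subset\mathbb{R}$ be the number field generated by the Frobenius--Perron
dimensions, and let $O$ be the completion of its ring of integers at $\fq$. By
\eqref{regular}, the image of $R_{\FP}/\FP(\B)$ in $\Gr(\B)\ot O$ is an
idempotent $e=\sum_Y e_Y[Y]$. Each $e_Y$ is a positive element of $L$, since $Y$
occurs in $P_Y$.

The map $\Gr(\Bt)\ot O\to\Gr(\B)\ot O$ is a surjection between finite products of
local rings. So $e$ lifts to an idempotent $\tilde e$, and by Lemma
\ref{idempotent} only $q$-regular objects occur in $\tilde e$. Since $e_Y\ne0$,
every $Y\in\Irr(\B)$ has a $q$-regular lift $Y^\circ=(Y,\lambda_Y)$.

We claim that all composition factors of $Y^\circ\ot Z^\circ$ are $q$-regular. If
$q$ is odd, then $(Y,-\lambda_Y)$ is also $q$-regular, so all simple objects are
$q$-regular. If $q=2$, then $(Y,-\lambda_Y)$ is singular, so
$\tilde e=\sum_Ye_Y[Y^\circ]$. The claim now follows from $\tilde e^2=\tilde e$
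and the positivity of the $e_Y$.

Finally, $\mu_{Y,Z}=(\lambda_Y\lambda_Z)^{-1}\,t_{Y^\circ\ot Z^\circ}$. By the
claim, its eigenvalues have order prime to $q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Traces of rotations}

In this section we study how the trace of the rotation of $V^{\ot m}$ depends on
$m$, and deduce congruences in $K(\B)$. Here $\B$ is a non-degenerate braided
finite tensor category and $M=M(\B)$.

\subsection{Polynomiality}\hfill

Fix a projective object $V$ of $\B$ and lift it to $\Bt$. If $N(\B)$ is odd we
take $t_V=\theta_V$ as in Lemma \ref{odd ribbon}, and otherwise we take any lift.
In both cases the eigenvalues of $t_{V^{\ot m}}$ are $M$-th roots of unity for
all $m$. For $W\in\B$ define
\begin{align*}
a_m(W)&:=\Tr\bigl(\rho_m^{1-m}\,\big|\,\Hom_\B(W,V^{\ot m})\bigr),\qquad m\ge1,\\
a_0(W)&:=(\ev_V\circ\coev'_V)\,\dim\Hom_\B(W,\one).
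\end{align*}
For $m\ge1$ this is a sum of roots of unity.

For $Y\in\B$ put $\kappa_Y:=(t_V\ot\id_Y)\circ\mu_{V,Y}$. This is a natural
automorphism of the exact functor $V\ot-$, and its eigenvalues are $M$-th roots
of unity. A natural endomorphism of this functor is determined by its value on a
projective generator. Hence
\begin{equation}\label{unipotent}
(\kappa^M-1)^s=0\qquad\text{for some }s\ge1.
\end{equation}
We shall express $a_m(W)$ as a linear function of $\kappa^m$.

\begin{lemma}\label{spiral}
Let $m\ge0$ and $X=V^{\ot m}$. For every $Y\in\B$,
$$\ptr_X\bigl((c_{V,X}\ot\id_Y)\circ(\id_V\ot\mu_{X,Y})\bigr)=\kappa_Y^m .$$
\end{lemma}
\begin{proof}
Lift $Y$ to $\Bt$ and use induction on $m$, the case $m=0$ being trivial. Let
$m\ge1$ and $X'=V^{\ot(m-1)}$. By \eqref{rotation}, the partial trace over the
first strand is $(\rho_m\ot\id_Y)\circ\mu_{X,Y}$. On the three strands $V,X',Y$
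the monodromy $\mu_{X,Y}$ is the braid $\sigma_2\sigma_1^2\sigma_2$. The relation
$\sigma_1\cdot\sigma_2\sigma_1^2\sigma_2=\sigma_2^2\sigma_1\sigma_2^2$ gives
$$(\rho_m\ot\id_Y)\circ\mu_{X,Y}
=(\id_{X'}\ot\kappa_Y)\circ(c_{V,X'}\ot\id_Y)\circ(\id_V\ot\mu_{X',Y}).$$
By induction, the partial trace of this morphism over $X'$ is
$\kappa_Y\circ\kappa_Y^{m-1}$.
\end{proof}

For $g:V\to V\ot X^*\ot X$ write
$[g]:=(\id_V\ot i_X)\circ g\in\Hom(V,V\ot\Lc)$. Let $\alpha_Y:\Lc\ot Y\to Y$ be
the morphism determined by
$$\alpha_Y\circ(i_X\ot\id_Y)=(\ev_X\ot\id_Y)\circ(\id_{X^*}\ot\mu_{X,Y}).$$
An element $h\in\Hom(V,V\ot\Lc)$ defines a natural endomorphism $\Phi(h)$ of
$V\ot-$ by $\Phi(h)_Y:=(\id_V\ot\alpha_Y)\circ(h\ot\id_Y)$. Finally, for
$X=V^{\ot m}$ with $m\ge 0$, put
$$g_m:=(c_{V,X^*}^{-1}\ot\id_X)\circ(\coev'_X\ot\id_V):
V\longrightarrow V\ot X^*\ot X,$$
where we have used the identification $X\ot V=V\ot X$.

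\begin{lemma}\label{drinfeld}
The linear map $\Phi$ is injective, and $\Phi([g_m])=\kappa^m$ for all $m\ge0$.
\end{lemma}
\begin{proof}
We have $\omega\circ(\id_\Lc\ot i_Y)=\ev_Y\circ(\alpha_{Y^*}\ot\id_Y)$. So
$\Phi(h)=0$ implies that $(\id_V\ot\omega)\circ(h\ot\id_\Lc)=0$. Since $\omega$
is non-degenerate, $h=0$.

Naturality of the braiding gives
$$(\id_V\ot\ev_X)\circ(c_{V,X^*}^{-1}\ot\id_X)
=(\ev_X\ot\id_V)\circ(\id_{X^*}\ot c_{V,X}).$$
Hence $\Phi([g_m])_Y$ is the partial trace computed in Lemma \ref{spiral}.
\end{proof}

\begin{lemma}\label{functional}
For each $W\in\B$ there is a linear functional $T_W$ on $\Hom(V,V\ot\Lc)$ such
that $T_W([g_m])=a_m(W)$ for all $m\ge0$.
\end{lemma}
\begin{proof}
Let $X,X'\in\B$ and $g:V\to V\ot X'^*\ot X$. Define $E(g):X'\to X$ by
$$c_{X'^*,X}\circ\ptr_V(g)=(E(g)\ot\id_{X'^*})\circ\coev_{X'}.$$
This does not involve lifts of $X$ or $X'$ to $\Bt$. For any morphism
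$f:X\to X'$ of $\B$ we have
$$E\bigl((\id_V\ot f^*\ot\id_X)\circ g\bigr)=E(g)\circ f,\qquad
E\bigl((\id_V\ot\id_{X'^*}\ot f)\circ g\bigr)=f\circ E(g).$$
The traces of these two endomorphisms, on $\Hom(W,X)$ and on $\Hom(W,X')$, are
equal. So the functionals
$$\Hom(V,V\ot X^*\ot X)\to\CC,\qquad
g\mapsto\Tr\bigl(E(g)\,\big|\,\Hom(W,X)\bigr),$$
are dinatural in $X$. Since $V$ is projective, the functor $\Hom(V,V\ot-)$ is
exact, so it preserves the cokernel defining $\Lc$. Therefore these functionals
factor through a single functional $T_W$ on $\Hom(V,V\ot\Lc)$.

We have $g_0=\id_V$, so $T_W([g_0])=a_0(W)$. Let $m\ge1$ and $X=V^{\ot m}$. By
naturality, $\coev'_X\ot\id_V=c_{V,X^*\ot X}\circ(\id_V\ot\coev'_X)$. Thus
$$g_m=(c_{V,X^*}^{-1}\ot\id_X)\circ(\id_{X^*}\ot c_{V,X})\circ
(c_{V,X^*}\ot\id_X)\circ(\id_V\ot\coev'_X).$$
In $\ptr_V(g_m)$ the closing arc slides across the strand $X^*$. By
\eqref{rotation} we obtain $\ptr_V(g_m)=(\id_{X^*}\ot\rho_m)\circ\coev'_X$. Now
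\eqref{casimir} gives
$$c_{X^*,X}\circ\ptr_V(g_m)=(\rho_mt_X\ot\id)\circ\mu_{X,X^*}\circ\coev_X
=(\rho_mt_X^{-1}\ot\id)\circ\coev_X .$$
Hence $E(g_m)=\rho_mt_X^{-1}=\rho_m^{1-m}$, as required.
\end{proof}

\begin{proposition}\label{polynomial}
For each $W\in\B$ and each residue $b$ modulo $M$, there is a polynomial
$\pi_{W,b}\in\Qb[x]$ such that $a_m(W)=\pi_{W,b}(m)$ for all $m\ge0$ with
$m\equiv b\pmod M$.
\end{proposition}
\begin{proof}
By \eqref{unipotent} and Lemma \ref{drinfeld},
$\sum_{j=0}^s(-1)^j\binom sj[g_{m+jM}]=0$ for all $m\ge0$. By Lemma
\ref{functional} the numbers $a_m(W)$ satisfy the same relation. So they are
given by a polynomial on each residue class. This polynomial takes algebraic
values at infinitely many integers, hence has algebraic coefficients.
\end{proof}

\subsection{Congruences for tensor powers}\hfill

\begin{proposition}\label{congruence}
For every projective $V\in\B$ there is an element $V^\natural\in K(\B)\ot\Qb$
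with the following properties.
\begin{enumerate}
\item[(1)] Let $q\nmid M$ and let $\fq$ be a prime above $q$. Then
$[V]^m\equiv V^\natural\pmod\fq$ for all sufficiently large powers $m$ of $q$
with $m\equiv1\pmod M$.
\item[(2)] For all but finitely many primes $r\equiv1\pmod M$, we have
$[V]^r\equiv V^\natural\pmod\fr$ for every prime $\fr$ above $r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $m\equiv1\pmod M$ be a power of a prime $q$, and let $\xi$ be an eigenvalue
of $\rho_m$. Then $\xi^m$ is an $M$-th root of unity, so $(\xi^{1-m})^m=1$. Hence
$\xi^{1-m}\equiv1\pmod\fq$, and
$$\dim\Hom(W,V^{\ot m})\equiv a_m(W)=\pi_{W,1}(m)\pmod\fq .$$
For $W\in\Irr(\B)$ the numbers on the left are the coordinates of $[V]^m$ in
$K(\B)$. Let $V^\natural$ be the element with the corresponding coordinates
$\pi_{W,1}(0)$. We have $\pi_{W,1}(m)\equiv\pi_{W,1}(0)\pmod\fq$ as soon as $m$
is divisible by a high enough power of $q$. This proves (1). If the coefficients
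of all the $\pi_{W,1}$ are integral at the primes above $q$, then the first power
suffices. This proves (2).
\end{proof}

\begin{proposition}\label{nilpotent}
Suppose that $\B$ is not semisimple and that $N(\B)$ is a power of $p$. Then the
class of every projective object $V$ is nilpotent in $K(\B)/pK(\B)$. In
particular $\FP(V)\equiv0\pmod\fp$ for every prime $\fp$ above $p$.
\end{proposition}
\begin{proof}
The composite $\ev_V\circ\coev'_V$ is zero, since otherwise $\one$ would be a
direct summand of the projective object $V^*\ot V$. So $\pi_{W,0}(0)=a_0(W)=0$.
Let $m$ be a large power of $p$. Then $M$ divides $m$, and all eigenvalues of
$\rho_m$ have $p$-power order. Therefore
$$\dim\Hom(W,V^{\ot m})\equiv a_m(W)=\pi_{W,0}(m)\equiv\pi_{W,0}(0)=0\pmod\fp$$
for all $W\in\Irr(\B)$. So $[V]^m\in pK(\B)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cauchy's theorem and cyclotomicity}

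In this section we prove the main results. We begin with a statement about
arbitrary characters, which is needed again in Section 7.

\begin{theorem}\label{codegree}
Let $\B$ be a non-degenerate braided finite tensor category, let $M=M(\B)$, and
let $\chi$ be a character of $\B$ with $f_\chi\ne0$. Then:
\begin{enumerate}
\item[(1)] All values of $\chi$ lie in $\QQ(\zeta_M)$.
\item[(2)] Every prime divisor of $f_\chi$ divides $N(\B)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $L$ be a finite Galois extension of $\QQ$ containing $\zeta_M$, the values of
$\chi$, and the coordinates of all $P_Y^\natural$, $Y\in\Irr(\B)$.

(1) Let $V=P_Y$ and $\sigma\in\Gal(L/\QQ(\zeta_M))$. By Chebotarev's theorem and
Proposition \ref{congruence}(2),
$$\sigma(\chi(V))\equiv\chi(V)^r\equiv\chi(V^\natural)\pmod\fr$$
for primes $\fr$ above infinitely many $r$. So
$\sigma(\chi(V))=\chi(V^\natural)$ is independent of $\sigma$, and
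$\chi(V)\in\QQ(\zeta_M)$. The same then holds for all projective objects. Since
$f_\chi\ne0$, there is a projective $V$ with $\chi(V)\ne0$. For any $X$ we get
$\chi(X)=\chi(X\ot V)/\chi(V)\in\QQ(\zeta_M)$.

(2) Write $R=R_\chi$ and $f=f_\chi$, and put
$R^\natural:=\sum_Y\chi(Y^*)P_Y^\natural$. Let $m$ be a power of a prime $q$, and
let $\fq$ be a prime above $q$. Assume that $[P_Y]^m\equiv P_Y^\natural$ for all
$Y$, and that $x^m\equiv x$ for all algebraic integers $x\in L$, modulo $\fq$.
The ring $K(\B)$ is commutative, so taking $m$-th powers is additive modulo
$\fq$. Together with \eqref{regular} this gives
\begin{equation}\label{key}
f^{m-1}R=R^m\equiv\sum_Y\chi(Y^*)^m[P_Y]^m\equiv R^\natural\pmod\fq .
\end{equation}

We use \eqref{key} twice. First, by Proposition \ref{congruence}(2) and
Chebotarev's theorem with $\sigma=1$, it applies with $m=q=r$ for infinitely many
primes $r$. Discard the finitely many prime divisors of $f$. For the remaining
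$r$, the congruence $f^r\equiv f$ gives $f^{r-1}\equiv1$, and so
$R\equiv R^\natural$. Hence $R^\natural=R$.

Second, let $q\nmid N(\B)$ and let $\fq$ be any prime above $q$. By Proposition
\ref{congruence}(1), \eqref{key} applies with $m=q^k$ whenever $k$ is large and
sufficiently divisible. Thus $f^{m-1}R\equiv R\pmod\fq$. The coefficient of
$[P_\one]$ in $R$ is $1$, so $f\not\equiv0\pmod\fq$.
\end{proof}

\begin{theorem}\label{cauchy}
Let $\B$ be a non-degenerate braided finite tensor category and let $q$ be a
prime. The following conditions are equivalent:
\begin{enumerate}
\item[(1)] $q$ divides $N(\B)$.
\item[(2)] $\FP(\B)$ lies in every prime above $q$.
\item[(3)] $\FP(\B)$ lies in some prime above $q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Condition (1) implies (2) by Theorem \ref{first half}, and (2) implies (3).
Condition (3) implies (1) by Theorem \ref{codegree}(2) with $\chi=\FP$.
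\end{proof}

\begin{corollary}\label{main corollary}
For every finite tensor category $\C$, the numbers $\FP(\C)$ and $\qexp(\C)$ have
the same prime divisors.
\end{corollary}
\begin{proof}
Apply Theorem \ref{cauchy} to $\Z(\C)$, whose dimension is $\FP(\C)^2$.
\end{proof}

\begin{corollary}\label{cyclotomic}
Let $\C$ be a finite tensor category and let $N=\qexp(\C)$. Then $\FP(\C)$ and
the Frobenius--Perron dimensions of all objects of $\C$ lie in $\ZZ[\zeta_{2N}]$.
\end{corollary}
\begin{proof}
By Theorem \ref{codegree}(1), the dimensions of objects of $\Z(\C)$ lie in
$\QQ(\zeta_{2N})$. So do $\FP(\C)=\FP(I(\one))$ and
$\FP(X)=\FP(I(X))/\FP(I(\one))$. These numbers are algebraic integers.
\end{proof}

\begin{example}
For a finite group $G$, the quasi-exponent of $\Rep(G)$ is the exponent of $G$.
So Corollary \ref{main corollary} contains the classical theorem of Cauchy. With
its symmetric braiding, $\Rep(G)$ has trivial monodromy. This shows that
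non-degeneracy cannot be omitted from Theorem \ref{cauchy}.
\end{example}

\begin{remark}
Corollary \ref{main corollary} concerns only the sets of prime divisors. We do
not obtain a bound on the power to which a prime divides the quasi-exponent.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite tensor categories of prime dimension}

In this section we show that a finite tensor category of prime dimension is
group-theoretical. We use a theorem of Gainutdinov and Runkel \cite{GR}: a
non-degenerate braided finite tensor category over $\CC$ which has a pivotal
structure contains a simple projective object. We also need the following version
of a standard fact about fusion categories.

\begin{lemma}\label{integral}
Let $\B$ be a braided finite tensor category whose dimension is an odd integer.
Then $\FP(Y)\in\ZZ$ for all $Y\in\Irr(\B)$.
\end{lemma}
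\begin{proof}
Write $d_Y=\FP(Y)$. Let $\sigma\in\Gal(\Qb/\QQ)$ and $\chi=\sigma\circ\FP$. The
number $\FP(\B)=\sum_{Y,Z}[P_Y:Z]\,d_Yd_Z$ is fixed by $\sigma$, and
$|\chi(Y)|\le d_Y$. Hence $\chi(Y)\chi(Z)=d_Yd_Z$ whenever $[P_Y:Z]>0$. It
follows that $\chi(Y)=\epsilon_Yd_Y$ and $\chi(P_Y)=\epsilon_Y\FP(P_Y)$ with
$\epsilon_Y=\pm1$.

Suppose that $\chi\ne\FP$. Applying $\chi$ to the identity
$[X]R_{\FP}=\FP(X)R_{\FP}$ gives $\sum_Y\epsilon_Yd_Y\FP(P_Y)=0$. Then
$\FP(\B)=2\sum_{\epsilon_Y=1}d_Y\FP(P_Y)$ is twice an algebraic integer, which is
a contradiction. So every $d_Y$ is rational.
\end{proof}

\begin{theorem}\label{prime}
Let $\C$ be a finite tensor category such that $\FP(\C)=p$ is a prime. Then $\C$
is equivalent to $\Vect_{\ZZ/p\ZZ}^\omega$ for some $3$-cocycle $\omega$. In
particular, every quasi-Hopf algebra of prime dimension is semisimple.
\end{theorem}
\begin{proof}
For fusion categories the assertion is \cite[Corollary 8.30]{ENO}. So assume that
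$\C$ is not semisimple.

Let $p=2$. Since $P_\one$ has length at least $2$, the object $\one$ is the only
simple object and $P_\one$ is a non-split extension of $\one$ by $\one$. This is
impossible in characteristic zero \cite[Theorem 4.4.1]{EGNO}.

Let $p$ be odd, and put $\B=\Z(\C)$. This category has dimension $p^2$. It is not
semisimple, because the forgetful functor preserves projective objects. By
Theorem \ref{first half}, $N(\B)$ is a power of $p$. By Lemma \ref{odd ribbon},
$\B$ is ribbon, hence pivotal. So it contains a simple projective object $V$, and
$V\not\cong\one$. By Lemma \ref{integral} and Proposition \ref{nilpotent},
$\FP(V)$ is an integer divisible by $p$. Therefore
$$p^2=\FP(\B)\ge\FP(V)^2+\FP(P_\one)>p^2,$$
which is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hopf algebras and Nichols algebras}

In this section $H$ is a finite dimensional Hopf algebra with antipode $S$. We
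first restate Cauchy's theorem for $H$, and then apply Theorem \ref{codegree} to
traces of automorphisms.

\subsection{The quasi-exponent of a Hopf algebra}\hfill

Let $D(H)$ be the Drinfeld double, with $R$-matrix $\mathcal{R}$ and Drinfeld
element $u$. Then $\Z(\Rep(H))=\Rep(D(H))$, and the monodromy is the action of
$\mathcal{R}_{21}\mathcal{R}$. In \cite{EG2}, $\qexp(H)$ is defined as the least
positive integer $n$ such that $u^n$ is unipotent. It is shown there that this
integer exists, and that it equals the exponent of the group $G(H)$ of grouplike
elements if $H$ is pointed.

\begin{corollary}\label{hopf}
The integers $\dim H$ and $\qexp(H)$ have the same prime divisors. In particular:
\begin{enumerate}
\item[(1)] If $H$ is pointed, then every prime dividing $\dim H$ divides
$|G(H)|$.
\item[(2)] If $\dim H$ is odd, then $S^2$ has odd order.
\end{enumerate}
\end{corollary}
\begin{proof}
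Let $N=N(\Rep(D(H)))$. By Corollary \ref{main corollary}, $N$ and $\dim H$ have
the same prime divisors. We have
$\Delta(u)=(\mathcal{R}_{21}\mathcal{R})^{-1}(u\ot u)$, and the two factors
commute. So $N$ divides $\qexp(H)$.

Conversely, let $q\nmid N$, and let $u_q$ be the $q$-part of the semisimple part
of $u$. The formula for $\Delta(u)$ shows that $u_q$ is grouplike. Its order is a
power of $q$, and it divides $\dim D(H)=(\dim H)^2$ by \cite{NZ}. Since
$q\nmid\dim H$, we get $u_q=1$. So $q\nmid\qexp(H)$.

Statement (1) is now immediate. For (2), recall that $S^2$ has finite order and
is given by conjugation by $u$. So $S^{2\qexp(H)}$ is unipotent of finite order,
hence is the identity.
\end{proof}

\begin{remark}
When $\dim H$ is a product of two distinct odd primes, statement (2) also follows
from the theorem of Zhen, Liu and Yu \cite{ZLY} that $H$ is then a group algebra
or the dual of one.
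\end{remark}

\subsection{Traces of automorphisms and Hilbert series}\hfill

If $\phi$ is an automorphism of a finite group $G$, then its trace on the group
algebra is the order of a subgroup of $G$. The next result is a weak form of this
fact which holds for every finite dimensional Hopf algebra.

\begin{theorem}\label{trace}
Let $\phi$ be a Hopf algebra automorphism of $H$ of finite order $n$. If
$\Tr(\phi)\ne0$, then every prime divisor of $\Tr(\phi)$ divides $n\dim H$.
\end{theorem}
\begin{proof}
Let $H'=H\rtimes\CC[\ZZ/n\ZZ]$, where a grouplike generator $g$ of $\ZZ/n\ZZ$
acts on $H$ by $\phi$. Let $D=D(H')$ and $\B=\Rep(D)$. Then $\chi(X):=\Tr(g|X)$
is a character of $\B$, and $\chi(X^*)=\Tr(g^{-1}|X)$.

Let $e_\lambda$ be the primitive idempotents of $\CC[\ZZ/n\ZZ]$, indexed so that
$ge_\lambda=\lambda e_\lambda$. Then $D=\bigoplus_\lambda De_\lambda$, and $P_Y$
occurs in $De_\lambda$ with multiplicity $\dim e_\lambda Y$. So the trace of
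$x\mapsto gxg^{-1}$ on $D$ is
$$\sum_\lambda\sum_Y\lambda^{-1}\dim(e_\lambda Y)\Tr(g|P_Y)=f_\chi .$$
On the other hand, $D=H'^*\ot H'$ as a vector space, and $g$ acts by conjugation
on $H'$ and by the contragredient action on $H'^*$. Hence
$$f_\chi=n^2\Tr(\phi)\Tr(\phi^{-1})=n^2|\Tr(\phi)|^2\ne0 .$$
By Theorem \ref{codegree}(2), every prime divisor of $\Tr(\phi)$ divides $N(\B)$.
By Theorem \ref{first half}, it then divides $\dim H'=n\dim H$.
\end{proof}

\begin{theorem}\label{hilbert}
Let $H=\bigoplus_{i\ge0}H_i$ be a finite dimensional graded Hopf algebra, and let
$\phi$ be a graded Hopf algebra automorphism of finite order. If the polynomial
$$h_\phi(z):=\sum_{i\ge0}\Tr(\phi|H_i)\,z^i$$
is not zero, then all its non-zero roots are roots of unity.
\end{theorem}
\begin{proof}
Let $n$ be the order of $\phi$, and let $\Omega$ be the finite set of roots of
unity at which $h_\phi$ vanishes. Suppose that $\beta\notin\Omega$ is a non-zero
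root of $h_\phi$. Then $\beta$ is algebraic. Choose a prime $\fq$ above some
$q\nmid n\dim H$ such that $\beta$ and all $\beta-\zeta$, $\zeta\in\Omega$, are
$\fq$-units.

There is a root of unity $\zeta$ of order prime to $q$ with
$\zeta\equiv\beta\pmod\fq$. By the choice of $\fq$ we have $\zeta\notin\Omega$.
So $h_\phi(\zeta)\ne0$, while $h_\phi(\zeta)\equiv h_\phi(\beta)=0\pmod\fq$. But
$h_\phi(\zeta)$ is the trace of the Hopf algebra automorphism that acts on $H_i$
as $\zeta^i\phi$, and this automorphism has order prime to $q$. This contradicts
Theorem \ref{trace}.
\end{proof}

\begin{corollary}\label{nichols}
Let $G$ be a finite group, and let $B=\bigoplus_{i\ge0}B_i$, with $B_0=\CC$, be a
finite dimensional graded Hopf algebra in the category of Yetter--Drinfeld
modules over $G$, for example a finite dimensional Nichols algebra. Then:
\begin{enumerate}
\item[(1)] The Hilbert series $\sum_i(\dim B_i)z^i$ is a product of cyclotomic
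polynomials.
\item[(2)] For every $g\in G$, all roots of $\sum_i\Tr(g|B_i)z^i$ are roots of
unity.
\item[(3)] Every prime dividing $\dim B$ divides $|G|$.
\end{enumerate}
\end{corollary}
\begin{proof}
The bosonization $H=B\#\CC[G]$ is a graded pointed Hopf algebra with $G(H)=G$. If
$\phi$ is conjugation by $g$, then $h_\phi(z)=|C_G(g)|\sum_i\Tr(g|B_i)z^i$. The
constant term is not zero, so (2) follows from Theorem \ref{hilbert}. Statement
(1) is the case $g=1$, since the Hilbert series has non-negative integer
coefficients and constant term $1$. Statement (3) follows from Corollary
\ref{hopf}(1).
\end{proof}

\begin{example}
A finite dimensional Nichols algebra over a $p$-group has $p$-power dimension.
The Fomin--Kirillov algebra $\mathcal{E}_n$ \cite{FK} is a connected graded Hopf
algebra in the category of Yetter--Drinfeld modules over the symmetric group
$S_n$. So whenever it is finite dimensional, its Hilbert series is a product of
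cyclotomic polynomials and no prime larger than $n$ divides its dimension. Our
results do not decide for which $n$ it is finite dimensional.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
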